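\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\mKN}{m_{\mathrm{KN}}}

\begin{document}

\title[Positive mass theorem with angular momentum and charge]
{Positive mass theorem with angular momentum and charge for non-maximal initial data sets with corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp inequality $m^2\ge\frac12\big(Q^2+\sqrt{Q^4+4\mathcal J^2}\big)$ for three-dimensional, axially symmetric Einstein--Maxwell initial data sets whose remaining matter is uncharged, carries no angular momentum, and satisfies the dominant energy condition. The data need not be maximal or simply connected. They may contain any number of black holes, have a trapped boundary, and have corners along a hypersurface. The proof couples the generalized Jang equation to the Brill coordinates of the Jang metric. It then shows that extreme Kerr--Newman minimizes the reduced harmonic energy when the potentials are prescribed only near infinity.
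\end{abstract}
\maketitle

\section{Introduction}

The inequality $m\ge\sqrt{|\mathcal J|}$ between mass and angular momentum is due to Dain \cite{Dain}. Its charged version,
\begin{equation}\label{main}
m\ \ge\ \mKN:=\bigg(\frac{Q^2+\sqrt{Q^4+4\mathcal J^2}}{2}\bigg)^{1/2},
\end{equation}
was obtained by Chru\'sciel and Costa \cite{CC,Costa} and refined in \cite{SZ,KW}. The right side is the mass of the extreme Kerr--Newman black hole. These theorems concern smooth, axially symmetric data which are maximal and simply connected and have exactly two ends. A connected minimal boundary was treated in \cite{BKS}. Alaee and Yau \cite{AY} extended \eqref{main} to maximal data with corners and a single black hole. The gravitational collapse argument which suggests \eqref{main} makes no use of maximality, of the topology, or of the number of black holes, so the inequality has been expected to hold without these assumptions.

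For maximal, simply connected data with several black holes, Chru\'sciel, Li, and Weinstein \cite{CLW} and Khuri and Weinstein \cite{KW} bounded the mass by the energy of a singular harmonic map, and left open the comparison of this energy with $\mKN$. In the uncharged case, Han, Khuri, Weinstein, and Xiong reduced that question to a black hole uniqueness statement \cite{HKWX1}, which they have since proved \cite{HKWX2}. Their electrovacuum uniqueness theorem \cite{HKWX3} assumes refined asymptotics of the harmonic maps, including analyticity at the axis.

For non-maximal data, Zhou \cite{Zhou} treated vacuum data with small mean curvature. Cha and Khuri \cite{CK1,CK2} reduced the single black hole case to a coupled system of Jang type, whose solvability they left open. A recent preprint of OpenAI \cite{OAI} proves the Kerr--Newman Penrose inequality, which implies \eqref{main}, without maximality. It applies to smooth electrovacuum data on the complement of a ball, bounded by a connected, outermost, outer area minimizing apparent horizon of area at least $4\pi\sqrt{Q^4+4\mathcal J^2}$.

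In this paper we prove \eqref{main} for data with corners, assuming neither maximality, nor simple connectivity, nor anything about the number or area of the horizons. As far as we know, the result is new even for smooth vacuum data, and even for smooth maximal data with several charged black holes.

The proof has two main parts. In the first we solve a truncated form of the Cha--Khuri system. The truncation makes a priori estimates possible, and the energy it loses is recovered in a limit. In the second we show that the reduced harmonic energy does not increase when the black holes are moved together. This rests on the maximum principle for the Weyl conformal factor discovered in \cite{HKWX2,HKWX3}. A blow-up argument and a boundary point lemma replace the asymptotic hypotheses of \cite{HKWX3}.

\section{Statement of main results}

An initial data set $(M,g,k,E,B)$ consists of a connected oriented Riemannian $3$-manifold, a symmetric $2$-tensor, and two vector fields. With $\Pi=k-(\tr k)g$, the constraint equations are
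\begin{equation}\label{constraints}
\begin{gathered}
16\pi\mu=R(g)+(\tr k)^2-|k|^2-2|E|^2-2|B|^2,\\
8\pi J=\dv\Pi+2E\times B,\qquad \dv E=\dv B=0.
\end{gathered}
\end{equation}
The data are \emph{axially symmetric} if they are invariant under an effective $U(1)$ action, whose $2\pi$-periodic generator we call $\eta$. An end is \emph{asymptotically flat} if it has coordinates in which $\eta$ is the standard rotation and
\[
g-\delta=o_5(r^{-1/2}),\qquad k,E,B=o_1(r^{-3/2}),\qquad \partial g,k,E,B\in L^2,\qquad \mu\in L^1 .
\]
As in \cite{AY,KW}, $m$ is the ADM energy of a designated end, $Q_e$ and $Q_b$ are its charges, and $Q^2=Q_e^2+Q_b^2$. We write $\mathcal J$ for its total angular momentum, including the electromagnetic contribution; see \eqref{constants}. This is the ADM angular momentum when $E$ and $B$ have Coulomb leading terms.

\begin{definition}
The data have corners along a compact, two-sided, invariant surface $\Sigma\subset\operatorname{int}M$ if they are smooth up to $\Sigma$ from each side, and the induced metric, $E\cdot\nu$, $B\cdot\nu$, and $k(\eta,\nu)$ agree on the two sides. Here the unit normal $\nu$ points from the side labelled $-$ to the side labelled $+$.
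\end{definition}

A component $S$ of $\partial M$ is \emph{weakly trapped} if $H+\tr_Sk\le0$ on $S$ or $H-\tr_Sk\le0$ on $S$, for the normal pointing into $M$. By \emph{bounded geometry} we mean a lower bound for the injectivity radius and bounds for $k$, the curvature, and their derivatives.

\begin{theorem}\label{thm1}
Let $(M,g,k,E,B)$ be a complete, axially symmetric initial data set with compact weakly trapped boundary and with corners along $\Sigma$; both $\partial M$ and $\Sigma$ may be empty or disconnected. Assume that there are finitely many asymptotically flat ends, one of them designated, and that away from these ends the geometry and $|\eta|$ are bounded. Suppose that $\mu\ge|J|$ and $J(\eta)=0$ away from $\Sigma$, and that
\begin{equation}\label{jump}
H_--H_+\ge|\Pi_-(\nu,\cdot)-\Pi_+(\nu,\cdot)|\qquad\text{on }\Sigma .
\end{equation}
Then $m\ge\mKN$.
\end{theorem}

In particular, any finite number of asymptotically cylindrical ends is allowed. Condition \eqref{jump} is the distributional dominant energy condition on $\Sigma$; compare \cite{Tsang,JW}. For maximal data, the proof needs only the energy and jump conditions of \cite{AY}.

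\begin{cor}\label{cor1}
If $\tr k=0$, then Theorem \ref{thm1} holds with $\mu\ge|J|$ replaced by $\mu\ge0$, with \eqref{jump} replaced by $H_-\ge H_+$, and with the trapping condition replaced by $H\le0$ on $\partial M$.
\end{cor}

Extreme Kerr--Newman data show that the bound is sharp for every $(\mathcal J,Q)$, and axially symmetric Majumdar--Papapetrou data also attain it. We do not classify the equality cases, and we do not treat the four-dimensional initial data sets of \cite{AY}.

To state the underlying variational result, let $\C_+=\{w=z+i\rho:\rho>0\}$, viewed as the orbit space of $\R^3$ minus the $z$-axis, and put $r=|w|$. For $\Psi=(U,p)$ with $p=(v,\chi,\psi)$, set $\omega=dv+\chi\,d\psi-\psi\,d\chi$ and
\[
e(\Psi)=|\nabla U|^2+\frac{e^{4U}}{\rho^4}|\omega|^2+\frac{e^{2U}}{\rho^2}\big(|\nabla\chi|^2+|\nabla\psi|^2\big),
\qquad I(\Psi)=\frac14\int_{\C_+}\rho\,e(\Psi)\,d\rho\,dz .
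\]
With $u=U-\log\rho$, the map $\Phi=(u,p)$ takes values in the complex hyperbolic plane with metric $du^2+e^{4u}\omega^2+e^{2u}(d\chi^2+d\psi^2)$. We say that $\Psi$ \emph{takes the value $p_0$} on an open interval of the axis if, near each compact subinterval, $U$ is bounded and the distance from $\Phi$ to the geodesic $\{p=p_0\}$ tends uniformly to zero as $\rho\to0$. Let $p_\pm=\pm(2\mathcal J,Q_e,Q_b)$.

\begin{definition}
A map $\Psi\in W^{1,1}_{loc}(\C_+)$ with $I(\Psi)<\infty$ is admissible if, outside some half disc, $e(\Psi)$ is locally bounded up to the axis, $\Psi$ takes the values $p_\pm$ on the two half axes, and
\begin{equation}\label{decay}
\dist\big(\Phi,(-\log\rho,p_\pm)\big)=o(r^{-1/2})\qquad\text{for }\pm z\ge0 .
\end{equation}
\end{definition}

\begin{theorem}\label{thm2}
Every admissible map satisfies $I(\Psi)\ge\mKN$.
\end{theorem}

Nothing is prescribed here on the bounded part of the axis.

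In Section \ref{sec3} we construct the potentials and smooth the corner. In Section \ref{sec4} we use a Jang deformation to produce admissible maps with energy at most $m+\epsilon$. Section \ref{sec5} studies harmonic maps with several punctures, and Section \ref{sec6} proves the main results.

\section{Smooth deformations of initial data sets across $\Sigma$}\label{sec3}

\subsection{Potentials}
By \eqref{constraints} and $J(\eta)=0$, the forms $\iota_\eta{\star}E$ and $\iota_\eta{\star}B$ are closed, and the differential of $\omega=\iota_\eta{\star}k(\eta)$ is twice their wedge product \cite[Section 2]{KW}. The tangential parts of all three forms are continuous across $\Sigma$, so these equations hold weakly on $M$. On the universal cover we therefore have invariant, locally Lipschitz potentials $p=(v,\chi,\psi)$ with
\[
d\chi=\iota_\eta{\star}E,\qquad d\psi=\iota_\eta{\star}B,\qquad dv+\chi\,d\psi-\psi\,d\chi=\omega .
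\]
They are constant on each component of the axis. On a chosen lift of the designated end, they can be normalized so that their values on the two half axes are
\begin{equation}\label{constants}
p_\pm=\pm(2\mathcal J,Q_e,Q_b).
\end{equation}
This defines $\mathcal J$.

\subsection{Reflection symmetric data}
Away from the axis write $g=q+|\eta|^2(d\phi+\mathcal A)^2$, where $q$ is the orbit space metric, and put $e_3=\eta/|\eta|$. The associated reflection symmetric data are
\[
g_0=q+|\eta|^2d\phi^2,\qquad k_0=k|_{\eta^\perp}+k(e_3,e_3)|\eta|^2d\phi^2 .
\]
They are smooth at the axis. Indeed, in normal coordinates about the axis $g=ds^2+a\,dz^2+s^2b\,(d\phi+c\,dz)^2$, where $a,b,c$ are smooth functions of $(s^2,z)$, and $g_0$ is obtained by deleting $c$. The quantities $H$ and $\tr_Sk$ of an invariant surface $S$ are unchanged. Put
\[
2\mu_0=R(g_0)+(\tr k_0)^2-|k_0|^2,\qquad J_0=\dv_{g_0}\big(k_0-(\tr k_0)g_0\big),
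\]
and $(a_1,a_2,a_3)=(d\chi/|\eta|,\,d\psi/|\eta|,\,\omega/|\eta|^2)$. The following Kaluza--Klein computation also appears in \cite{OAI}.

\begin{lemma}
Away from $\Sigma$, every horizontal vector $V$ with $|V|\le1$ satisfies
\begin{equation}\label{dec}
\mu_0-J_0(V)\ \ge\ \mathcal E(V):=\sum_{i=1}^3\big(|a_i|^2-a_i(V)^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Up to a rotation by a right angle, the $a_i$ are the horizontal parts of $E$, $B$, and $k(e_3)$. Define $\sigma$ by $|\eta|\,d\mathcal A=2\sigma\,dA_q$. Then $R(g_0)=R(g)+2\sigma^2$ and $|k|^2=|k_0|^2+2|a_3|^2$, and $J_0=\dv\Pi\pm2\sigma a_3$ on horizontal vectors. With $(b_1,b_2,b_3)=(B\cdot e_3,E\cdot e_3,\sigma)$, the constraints give
\[
\mu_0-J_0(V)=8\pi\big(\mu-J(V)\big)+\sum_i\big(|a_i|^2+b_i^2\pm2b_i\,a_i(V)\big).
\]
Completing the squares proves the claim, whatever the signs.
\end{proof}

By \cite[Theorem 2.7 and Section 3]{Chr}, applied after filling in the designated end, this end has a Brill coordinate $w_0=z+i\rho$. That is,
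\begin{equation}\label{brill}
g_0=e^{2\alpha-2U}(d\rho^2+dz^2)+\rho^2e^{-2U}d\phi^2,
\end{equation}
where $U,\alpha=o_1(r^{-1/2})$, and Brill's mass formula says that
\begin{equation}\label{flux}
m=\lim_{r\to\infty}m(r),\qquad m(r):=\frac14\int_{\{|w_0|=r,\ \rho>0\}}\big(\rho\,\partial_r(2U-\alpha)+\alpha\,\partial_r\rho\big)\,ds .
\end{equation}

\subsection{Smooth deformation}
From now on, the energy condition enters only through \eqref{dec}.

\begin{prop}\label{smooth}
For each $\epsilon>0$ there is a complete, simply connected manifold $\tilde M$ without boundary, with reflection symmetric data $(g,k)$ and a closed connected invariant region $\tilde M_0$, such that the following hold.
\begin{enumerate}
\item[(a)] $\tilde M_0$ contains a copy of the designated end, with the same coordinate $w_0$ and the same potentials. In this end $U,\alpha=o_1(r^{-1/2})$, $k=o(r^{-3/2})$, $k\in L^2$, and $\limsup m(r)\le m+\epsilon$.
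\item[(b)] Away from this end $|\eta|$ is bounded, and $g$ and $k$ are bounded in $C^{2,3/4}$ and $C^{1,3/4}$, respectively, in charts of uniform size.
\item[(c)] The potentials are defined on $\tilde M_0$, and \eqref{dec} holds almost everywhere there.
\item[(d)] Each component of $\partial\tilde M_0$ is the zero set of a uniform collar coordinate $d\in[-3,1]$ that is positive inside $\tilde M_0$. For the normal along $\nabla d$, its level sets satisfy $H_d+\tr_dk\le-c_0$ throughout the collar or $H_d-\tr_dk\le-c_0$ throughout the collar, where $c_0>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Cut each non-designated asymptotically flat end along a large sphere. This adds a trapped boundary component. We smooth the corner as in \cite{Miao}; see also \cite{JW}. In Gaussian coordinates $g=dt^2+\gamma(t)$ on both sides of $\Sigma$, convolve the components of $\gamma$ and $k$ in $t$ with a standard mollifier $\varphi_\delta\ge0$. Patch the result to the original data with a fixed cutoff function of $t$, and leave the potentials unchanged. The new data $(g_\delta,k_\delta)$ are invariant, $g_\delta$ is uniformly Lipschitz, $k_\delta$ is uniformly bounded, and both converge smoothly on each side away from $\Sigma$. The Gauss and Riccati equations give
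\[
\tfrac12R(g_\delta)=(H_--H_+)\varphi_\delta+O(1),
\]
and direct differentiation gives $\dv\Pi_\delta=(\Pi_+-\Pi_-)(\nu,\cdot)\varphi_\delta+O(1)$. The $a_i$ remain bounded. So does $\sigma$, since it is a component of the second fundamental form of the level sets of $t$. By \eqref{jump}, inequality \eqref{dec} therefore fails by at most a smooth invariant function $s_\delta\ge0$, supported in a fixed compact set, with $\|s_\delta\|_{L^4}\to0$.

To remove this error we solve, for the data $(g_\delta,k_\delta)$, an equation of the type used in \cite{Jar}:
\begin{equation}\label{poisson}
-\Delta y=|k||\nabla y|+s_\delta,\qquad \partial_\nu y=-\delta\ \text{ on }\partial M .
\end{equation}
We first work on large compact invariant domains, with $y=0$ on a sphere in the designated end and zero Neumann data on the other new boundary components. The equation may be read as a linear equation with bounded drift. Hence solutions are unique, invariant, and nonnegative, and they attain their maximum in a fixed compact set. The supersolution $r^{-1}-r^{-5/4}$ gives $y\le Cr^{-1}\sup y$ in the end. Moreover
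\[
\sup y\le C(\|s_\delta\|_{L^4}+\delta),
\]
uniformly in $\delta$ and in the domain. Otherwise, by local $W^{2,4}$ estimates, the functions $y/\sup y$ would subconverge to a solution of a homogeneous Neumann problem that attains its maximum and decays in the end, contradicting the strong maximum principle. These estimates give existence by the Leray--Schauder theorem, and then a solution on $M$ by exhaustion.

Now pass to $\big((1+y)^4g_\delta,(1+y)^2k_\delta\big)$, rescaling $V$ to preserve its length. The left side of \eqref{dec} becomes
\[
(1+y)^{-4}\Big(\mu_0-J_0(V)-\frac{4}{1+y}\big(\Delta y+k(\nabla y,V)\big)\Big),
\]
and the right side becomes at most $(1+y)^{-8}\mathcal E(V)$. So \eqref{dec} holds for small $\delta$. The boundary condition in \eqref{poisson} makes $\partial M$ strictly trapped. In the end, $U$ changes by $-2\log(1+y)$ and $|\nabla y|\le Cr^{-2}\sup y$, which gives (a).

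Finally, attach a half cylinder to each boundary component, extend the data invariantly, and pass to the universal cover. The action lifts because it has fixed points. Keep the chosen lift of the designated end, cut the other lifts along large spheres, and attach half cylinders there too. Let $\tilde M$ be the resulting manifold with its reflection symmetric data, and let $\tilde M_0$ be the complement of the attached pieces. The orbit space of $\tilde M$ has nonempty boundary and trivial orbifold fundamental group. Thus it is a simply connected surface bounded by the axis, and there are no exceptional orbits. Properties (b)--(d) follow from the construction.
\end{proof}

\section{Jang deformation coupled to Brill coordinates}\label{sec4}

In this section $(g,k)$ denotes the data of Proposition \ref{smooth}.

\subsection{The coupled system}
For invariant functions $f$ and $l=e^\lambda$, set
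\begin{gather*}
\bar g=g+l^2df^2,\qquad W=\sqrt{1+l^2|\nabla f|^2},\qquad V=W^{-1}l\nabla f,\\
h=W^{-1}\big(l\nabla^2f+dl\otimes df+df\otimes dl\big).
\end{gather*}
The generalized Jang operator of Bray and Khuri is
\begin{equation}\label{jang}
\cH(f,l)=\tr_{\bar g}(h-k)=\dv_gV+W^{-2}V(\lambda)-\tr_{\bar g}k .
\end{equation}
Let $A=h-k$, and let $X$ be the vector field which is $g$-dual to $(A-(\tr_gA)g)(V,\cdot)$. Where $\cH(f,l)=0$, the generalized Schoen--Yau identity \cite{BK} reads
\begin{equation}\label{SY}
\tfrac12R(\bar g)=\mu_0-J_0(V)+\tfrac12|A|_{\bar g}^2+|X|_{\bar g}^2-l^{-1}\dv_{\bar g}(lX).
\end{equation}

Fix $R$ so large that $H>|\tr_{S_R}k|$ on $S_R=\{|w_0|=R\}$. We shall solve for $f$ inside $S_R$, with $f=0$ on $S_R$, and put $\bar g=g$ and $X=0$ outside. Let $\bar q$ be the metric which $\bar g$ induces on the \emph{meridian surface} $\{\phi=0,\pi\}$, the double of the orbit space. A \emph{Brill coordinate} for $\bar g$ is an injective $\bar q$-conformal map $w=z+i\rho$ from this surface into $\C$, which turns the reflection into complex conjugation and satisfies $w=w_0+O(1/w_0)$ at infinity. In this coordinate $\bar g$ has the form \eqref{brill}, with $U=\log(\rho/|\eta|)$.

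Such a map $w$ is a normalized univalent function of $w_0$ on $\{|w_0|>R\}$. These functions form a compact family, and by \cite[Chapter 1]{Pom}
\begin{equation}\label{classS}
|w|\le2|w_0|\ \text{ outside }S_R,\qquad |w|\le2R\ \text{ inside }S_R .
\end{equation}
Passing from $w_0$ to $w$ changes $U$ and $\alpha$ by $O_1(r^{-2})$, so it does not affect the limiting flux in \eqref{flux}.

Cha and Khuri \cite{CK1} proposed the coupling $\lambda=U$. We use instead
\begin{equation}\label{coupling}
\lambda=b(\rho)\Lambda(U),
\end{equation}
where $\Lambda\in C_c^\infty(\R)$, and $b:[0,\infty)\to[0,1]$ is smooth and vanishes near $0$. Then $\lambda$ is bounded, and it vanishes on $\{|\eta|\le2c_1\}$ for some $c_1>0$.

\begin{prop}\label{exist}
There is a connected invariant domain $\Omega\subset\tilde M_0$ inside $S_R$, containing $S_R$ as its boundary, and a function $f$ on $\Omega$ vanishing on $S_R$, with the following properties. The metric $\bar g$ on $\Omega\cup\{|w_0|\ge R\}$ is complete and has a Brill coordinate. On $\Omega$, both $\cH(f,l)=0$ and \eqref{coupling} hold, and $\bar g$ is bounded in $C^2$ in charts of uniform size.
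\end{prop}

\begin{proof}
\emph{Step 1: the approximating problem.} The part of the orbit space inside $S_R$ is exhausted by discs cut out by finitely many arcs which end on the axis. These arcs correspond to invariant spheres. Cap them off, extending $k$ without increasing $\sup|k|$ by more than a fixed factor. This gives balls $M_j$ with boundary $S_R$.

Fix an invariant cutoff $\theta$ which equals $1$ on $\tilde M_0$ and vanishes on and beyond the level sets $\{d=-1\}$. Put $F=\pm F_0(1-\theta)$, where on each collar the sign is the one in Proposition \ref{smooth}(d). The constant $F_0>0$ is chosen in Step 5 and depends only on $(g,k)$. For $0<\tau\le1$ consider
\begin{equation}\label{reg}
\cH(f,l)=\tau f-F\ \text{ on }M_j,\qquad f=0\ \text{ on }S_R .
\end{equation}
The maximum principle gives $|\tau f|\le C$, independently of $l$, $j$, and $\tau$.

Our barriers have the form $L=K\log(1-d)$, where $d<1$ is a bounded function without critical points and $K$ is large. By \eqref{jang},
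\begin{equation}\label{barrier}
\cH(\pm L,l)=\mp H_d-\tr_dk+O\big(K^{-1}(1+|d\lambda|_{\bar g})\big).
\end{equation}
At a point where a barrier touches $f$, the two functions define the same $\bar g$. Taking for $d$ a large multiple of $R-|w_0|$, we obtain
\begin{equation}\label{bdry}
|f|\le C\dist(\cdot,S_R)\quad\text{near }S_R,
\end{equation}
where $C$ depends on $\sup|d\lambda|_{\bar g}$ near $S_R$.

Suppose first that $\lambda\in C^{2,1/2}(M_j)$ is given. Then \eqref{reg} prescribes the mean curvature of the graph in $g+l^2dt^2$ to be $\tau t$ plus a $t$-independent function of the position and the normal. As in \cite{SY}, the Jacobi equation for $\partial_t$ gives $\tau(1-W^{-2})\le C/W$ at an interior minimum of $l/W$. Together with \eqref{bdry}, this bounds $\nabla f$. The continuity method, in which $k$ and $F$ are scaled to zero, yields a unique and hence invariant solution $f\in C^{3,1/2}$.

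The measurable Riemann mapping theorem \cite{AB} now gives a unique Brill coordinate $w$, which depends continuously on $\bar q$. By Schauder estimates, which at $S_R$ are those for transmission problems \cite[Chapter 3]{LU}, the map
\[
\mathcal T(\lambda)=\theta\,b(\rho)\Lambda(U)
\]
is continuous on the invariant functions in $C^{2,1/2}(M_j)$, and it takes bounded sets to bounded sets of $C^{2,3/4}$. So $\mathcal T$ is compact. We next estimate the solutions of $\lambda=s\mathcal T(\lambda)$ for $0\le s\le1$. The estimates of Steps 2 and 3 are local. They are independent of $s$ and $\tau$, and away from the caps they are independent of $j$.

\emph{Step 2: estimates away from the axis.} Let $\mathcal S$ be the graph of $f$ over the orbit space, in the metric $q+dt^2$. Its induced metric is uniformly equivalent to $\bar q$. We claim that
\[
\Theta:=|\mathrm{II}_{\mathcal S}|+|dw|_{\bar q}\le C\qquad\text{on }\{|\eta|\ge c_1\}.
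\]

We begin with an area bound. We have $|d\lambda|_{\bar q}\le C(1+|dw|_{\bar q})$, and $\int|dw|^2_{\bar q}\,dA_{\bar q}\le CR^2$ by \eqref{classS}. On $\{|\eta|\ge c_1/2\}$, equation \eqref{jang} gives $|\dv_qV|\le C+W^{-1}|d\lambda|_{\bar q}$. By the Cauchy--Schwarz inequality, $\int_{B_{2a}}|\dv_qV|\,dA_q\le Ca$ on small $q$-discs. Let $T$ be the nearest point projection of $\R$ onto $[t_0-a,t_0+a]$. Multiply $\dv_qV$ by $T(f)-T(0)$ and by a cutoff for $B_a$, and integrate by parts. Since $W\le1+lV(f)$, we get
\begin{equation}\label{area}
\operatorname{Area}\big(\mathcal S\cap(B_a\times[t_0-a,t_0+a])\big)\le Ca^2 .
\end{equation}

Next, the equation can be written in the parametric form
\begin{equation}\label{param}
H_l+2W^{-1}\bar g(dl,dt)-\tr_{\bar g}k=\tau t-F,
\end{equation}
where $H_l(x)$ is the mean curvature of the graph in the product metric $g+l(x)^2dt^2$, with $l$ frozen at $x$. When $\mathcal S$ is written as a graph over a tangent plane, \eqref{param} is a uniformly elliptic quasilinear equation. Its leading coefficients depend on $l$, and its lower order term is affine in $dl$. Where $\Theta$ is bounded, $\bar q$ is uniformly Lipschitz in these charts. Schauder estimates then bound, in turn, $w$ and $l$ in $C^{1,3/4}$, the local graphs in $C^{2,3/4}$, $w$ and $l$ in $C^{2,3/4}$, and the local graphs in $C^{3,3/4}$. These estimates hold up to $S_R$.

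Suppose the claim fails. Choose points which maximize $\Theta$ times the distance to the edge of a small $q$-disc, and rescale so that $\Theta=1$ at these points. Then $\Theta\le2$ on balls of radius tending to infinity. The rescaled surfaces subconverge in $C^2$ to a complete surface $\mathcal S_\infty$ in $\R^3$, and the maps $w$ subconverge in $C^1$. If $\mathcal S_\infty$ has a boundary, this is a horizontal line, and we attach along it the flat half plane which is the limit of the exterior region. By \eqref{area}, the resulting surface has quadratic area growth, so it is parabolic. The limit of $w$ is bounded and holomorphic on it, hence constant. Therefore the limit of $l$ is constant, and by \eqref{param} $\mathcal S_\infty$ is minimal for a flat metric.

Extend $\mathcal S_\infty$ by Schwarz reflection if it has a boundary. The vertical component $n_t$ of its normal is nonnegative and satisfies $\Delta n_t=-|\mathrm{II}|^2n_t$. By parabolicity it is constant. If $n_t>0$, then $\mathrm{II}=0$. If $n_t=0$, the surface is a vertical minimal cylinder, and again $\mathrm{II}=0$. This contradicts $\Theta=1$ and proves the claim. In particular $|d\lambda|_{\bar g}\le C$, so \eqref{barrier} and \eqref{bdry} hold uniformly.

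\emph{Step 3: estimates near the axis.} On $\{|\eta|<2c_1\}$ we have $l=1$, so \eqref{reg} is the ordinary regularized Jang equation and the graph in $M_j\times\R$ has bounded mean curvature. Such graphs are locally graphs over their tangent planes, of uniform size and with uniform $C^{3,3/4}$ bounds; see \cite{SY} and \cite[Appendix A]{Eich}. Near $S_R$, the bound \eqref{bdry} and the interior gradient estimate \cite[Section 2]{Eich} control $\nabla f$, and the usual boundary estimates \cite[Chapters 6 and 13]{GT} apply. Combining this with Step 2, we see that the whole graph in $M_j\times\R$ has uniform local $C^{3,3/4}$ bounds, and that $l$ is bounded in $C^{2,3/4}$ on it.

\emph{Step 4: the gradient estimate.} Near a point where $W$ is large, write the graph as $x^1=\varphi(x^2,x^3,t)$, where $\varphi_t>0$ is comparable to $1/W$. At a jet with $\varphi_t=0$ and $D\varphi_t=0$, that is, at the jet of a vertical cylinder, the left side of \eqref{param} does not depend on $(l,dl)$. Its derivatives with respect to $l$ and $dl$ are therefore $O(|\varphi_t|+|D\varphi_t|)$. Differentiating \eqref{param} in $t$ gives
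\begin{equation}\label{jacobi}
-a^{ij}D_{ij}\varphi_t+a^iD_i\varphi_t+a^0\varphi_t=\tau,
\end{equation}
a uniformly elliptic equation with bounded coefficients. Now $\varphi_t\ge0$ is bounded in $C^{2,3/4}$. So at a point where it is small, its gradient and the negative part of its Hessian are small as well. By \eqref{jacobi}, $\varphi_t$ has a positive lower bound, that is, $W\le C(j,\tau)$. Hence $\lambda$ is bounded in $C^{2,1/2}(M_j)$, and $\mathcal T$ has a fixed point by the Leray--Schauder theorem.

\emph{Step 5: the limit.} Take a fixed point for each $j$, with $\tau=1/j$. Based at $S_R\times\{0\}$, the graphs subconverge to a complete connected hypersurface with boundary $S_R\times\{0\}$. It is not vertical along $S_R$, by \eqref{bdry}. By \eqref{jacobi} with $\tau=0$ and the strong maximum principle, it is nowhere vertical. Being a limit of graphs, it is the graph of $f=\lim f_j$ over a domain $\Omega$. The maps $w_j$ subconverge by \eqref{classS}, and their limit is injective by Hurwitz's theorem.

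It remains to show that $\Omega$ misses $\partial\tilde M_0$, for then $\theta=1$ and $F=0$ on $\Omega$. Consider a collar with $H_d+\tr_dk\le-c_0$; the other case is symmetric. Around each point $x$ of $\{d=-2\}$ there is a ball of fixed radius on which $l=1$ and $F=F_0$. The upper hemisphere over this ball satisfies $|\cH|\le C_1$, where $C_1$ depends only on $(g,k)$. We take $F_0=C_1+1$. The difference between $f_j$ and the hemisphere has an interior minimum at some point $x'$, and \eqref{reg} gives $f_j(x)\ge f_j(x')\ge1/\tau$.

Now fix $x_0\in\{d=0\}$. Add to $d$ a nonnegative proper function which vanishes at $x_0$ and has small first and second derivatives, and call the result $d'$. The region $\{d\ge-2,\ d'<1\}$ is bounded. Put $c_2=\min(1,c_0/2)$. By \eqref{barrier}, the function
\[
c_2/\tau+K\log\big((1-d')/3\big)
\]
is a lower barrier for $f_j$ on this region when $j$ is large, with $K$ independent of $j$. So $f_j(x_0)\to\infty$, and $x_0\notin\Omega$.
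\end{proof}

\subsection{The mass inequality}
Let $Z\subset\{|w|\le2R\}$ be the compact set omitted by the Brill coordinate of Proposition \ref{exist}. It represents the ends of $\Omega$. In this subsection norms and derivatives on $\C_+\setminus Z$ are Euclidean, and $X$ is identified with the $1$-form $\bar g(X,\cdot)$. From \eqref{brill} we compute
\begin{align*}
\tfrac12\rho e^{2\alpha-2U}R(\bar g)&=\dv\big(\rho\nabla(2U-\alpha)\big)+\alpha_\rho-\rho|\nabla U|^2,\\
\rho e^{2\alpha-2U}\,l^{-1}\dv_{\bar g}(lX)&=\dv(\rho X)-\rho X\cdot\nabla(U-\lambda).
\end{align*}
Since $\bar q^{-1}=q^{-1}-V\otimes V$, we also have $e^{2\alpha-2U}\mathcal E(V)=e(\Psi)-|\nabla U|^2$ for $\Psi=(U,p)$. Thus \eqref{dec} and \eqref{SY} give, in the sense of distributions on $\C_+\setminus Z$,
\begin{equation}\label{key}
\begin{gathered}
\dv\big(\rho(2\nabla U+X-\nabla\alpha)\big)+\alpha_\rho\ \ge\ \rho\,\mathcal G-\rho\,\mathcal R,\\
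\mathcal G=e(\Psi)+|X|^2+X\cdot\nabla(U-\lambda).
\end{gathered}
\end{equation}
Here the measure $\mathcal R$ is $|k|^2dA_q$ outside $S_R$, plus $H^{-1}(\tr_{S_R}k)^2ds_q$ on $S_R$.

To check the terms in $\mathcal R$, note that $\frac12R(g)\ge\mathcal E(0)-|k|^2$ outside $S_R$. On $S_R$ the two induced metrics agree, so $U$ and $\alpha$ are continuous. The singular part of the left side of \eqref{key} is $\rho(\bar H-\bar g(X,\bar\nu)-H)\,ds_q$, where the normals point outward. Write $V=a\nu$ on $S_R$. Then $\bar H=H/W$ and $\bar g(X,\bar\nu)=-Wa(aH-\tr_{S_R}k)$. As in \cite{LY},
\[
\bar H-\bar g(X,\bar\nu)=\frac{H-a\tr_{S_R}k}{\sqrt{1-a^2}}\ge\sqrt{H^2-(\tr_{S_R}k)^2}\ge H-\frac{(\tr_{S_R}k)^2}{H}.
\]
By \eqref{classS} and the decay of $k$, we may fix $R$ so large that
\begin{equation}\label{small}
\int\rho\,d\mathcal R\le4\epsilon\qquad\text{for every choice of $b$ and $\Lambda$.}
\end{equation}

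From now on we assume $-\frac1{10}\le\Lambda'\le1$, so that on $\Omega$
\begin{equation}\label{room}
|\nabla(U-\lambda)|\le\tfrac{11}{10}|\nabla U|+|\Lambda b'| .
\end{equation}
To integrate \eqref{key} we need two lemmas.

\begin{lemma}\label{koebe}
On bounded subsets of $\C_+\setminus Z$,
\[
e^{U-\alpha}\le C\min\big(1,\dist(w,Z)\big),\qquad U\le C,\qquad \alpha\ge-C\min\big(1,|\eta|^{1/2}\big).
\]
\end{lemma}

\begin{proof}
The metric $\bar q$ is uniformly Lipschitz in charts of uniform size, if Gaussian coordinates are used across $S_R$. So it has isothermal charts of uniform size with uniform $C^{1,1/2}$ bounds, and those centered on the axis may be taken symmetric. In these charts $w$ is bounded and univalent. Since $e^{U-\alpha}=|d\rho|_{\bar q}$, Koebe's quarter theorem gives the first estimate.

A short orbit has a center of mass, which is a fixed point. So where $|\eta|$ is small, it is comparable to the $\bar g$-distance $s$ from the axis, and $|\eta|=s(1+O(s))$. There, Koebe's distortion theorem gives $\rho=s|d\rho|_{\bar q}(1+O(s^{1/2}))$. Hence
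\[
e^{-\alpha}=|\eta||d\rho|_{\bar q}/\rho=1+O(|\eta|^{1/2}),\qquad e^U=\rho/|\eta|\le C.
\]
Where $|\eta|$ is not small, $U\le C$ is clear. In that case $w$ omits the real axis on a disc of uniform size, so $|d\rho|_{\bar q}\le C\rho$ and $e^{-\alpha}\le C$.
\end{proof}

\begin{lemma}\label{polar}
The set $Z\cap\C_+$ has zero logarithmic capacity.
\end{lemma}

\begin{proof}
Let $D\Subset\C_+$ be a small disc centered at a point of $\partial Z$, and put $\beta=\alpha-2U$. By Lemma \ref{koebe}, $\beta$ is bounded below on $D\setminus Z$ and tends to $+\infty$ at $Z$. Since $(\frac{11}{10})^2<\frac43$, inequalities \eqref{key} and \eqref{room} give
\[
\dv(X-\nabla\beta)\ge\mathcal G-\rho^{-1}(X_\rho+2U_\rho)\ge\tfrac23|X|^2-C\quad\text{on }D\setminus Z .
\]
Hence every Lipschitz function $\varphi$ with compact support in $D\setminus Z$ satisfies
\[
\int\big(2\varphi\nabla\varphi\cdot\nabla\beta+\tfrac32|\nabla\varphi|^2+C\varphi^2\big)\ge0 .
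\]
Take $\varphi=\xi\gamma$, where $\gamma=\exp(-c\beta-(1-c)(\beta-N)_+)$ and $0<c<1$. Then $\nabla\gamma=-a\gamma\nabla\beta$ with $a\in\{c,1\}$. Since $2a-\frac32a^2\ge\frac a2$, Young's inequality gives
\[
c^2\int\xi^2\gamma^2|\nabla\beta|^2\le C\int\gamma^2\big(|\nabla\xi|^2+\xi^2\big).
\]
By completeness, there are compactly supported cutoffs on the meridian surface which tend to $1$ and whose $\bar q$-gradients tend uniformly to zero. Since $\gamma e^{\alpha-U}$ is bounded for fixed $N$, these cutoffs show that the last inequality holds for all $\xi\in C_c^\infty(D)$.

Let $N\to\infty$. We find that the continuous functions $e^{-c\beta}$, extended by zero on $Z$, are bounded in $H^1_{loc}(D)$ uniformly in $c$. As $c\to0$ they tend to the characteristic function of $D\setminus Z$. This function is then in $H^1_{loc}$, so it equals $1$ almost everywhere. Convex combinations of the $e^{-c\beta}$ vanish on $Z$ and converge strongly to $1$ in $H^1_{loc}$. Thus $Z\cap D$ has zero capacity. Since $\C_+$ is connected, it follows that $Z\cap\C_+$ has no interior, and the lemma is proved.
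\end{proof}

\begin{prop}\label{mass}
There is an admissible map $\Psi$ with $I(\Psi)\le m+2\epsilon$.
\end{prop}

\begin{proof}
Put $Y=2\nabla U+X$ and $G_c(\alpha)=(1-e^{-c\alpha})/c$, where $c>0$ is small. Let $\xi=\xi_1(\rho)\xi_2$. Here $\xi_1$ is a nondecreasing logarithmic cutoff which vanishes near the axis, with $\int\rho\,\xi_1'^2d\rho\to0$ as $\xi_1\to1$. The cutoff $\xi_2$ vanishes near $Z\cap\operatorname{supp}\xi_1$ and tends to $1$ in $H^1$, as Lemma \ref{polar} permits.

Multiply \eqref{key} by $\xi^2e^{-c\alpha}$ and integrate by parts over a large half disc $D_r$. The weight produces the term $c|\nabla\alpha|^2$, which absorbs the cross terms containing $\nabla\alpha$. We obtain
\begin{multline*}
\int_{D_r}\xi^2e^{-c\alpha}\rho\,(\mathcal G-c|Y|^2)
\le\int_{|w|=r}\xi^2\big(e^{-c\alpha}\rho\,\partial_r(2U-\alpha)+G_c(\alpha)\partial_r\rho\big)\\
+\int e^{-c\alpha}\rho\,d\mathcal R+\frac8c\int_{D_r}e^{-c\alpha}\rho|\nabla\xi|^2-\int_{D_r}G_c(\alpha)\,\partial_\rho\xi^2 .
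\end{multline*}
By \eqref{room}, $\mathcal G-c|Y|^2\ge\frac14(e(\Psi)+|X|^2)-C$, so Fatou's lemma applies on the left. By Lemma \ref{koebe}, $e^{-c\alpha}$ and $G_c(\alpha)$ are bounded for fixed $c$, and $-G_c(\alpha)\le C\alpha_-\le C$ uniformly in $c$. Let $\xi_2\to1$, then $\xi_1\to1$, and then $c\to0$. This gives
\begin{equation}\label{pass}
\int_{D_r}\rho\,\mathcal G\le4m(r)+\int\rho\,d\mathcal R+C\limsup_{\xi_1\to1}\int_{D_r}\alpha_-\,\partial_\rho\xi_1^2 .
\end{equation}

The last term is finite, so $\int_{D_r}\rho|\nabla U|^2<\infty$. Almost every line $z=\text{const}$ misses $Z\cap\C_+$, and on almost every such line the Cauchy--Schwarz inequality gives $|U|=O(|\log\rho|^{1/2})$. On these lines $|\eta|=\rho e^{-U}\to0$ as $\rho\to0$, and so $\alpha_-\to0$ by Lemma \ref{koebe}. By dominated convergence, the last term in \eqref{pass} is in fact zero. Letting $r\to\infty$ and using \eqref{small}, we get $\int\rho\,\mathcal G\le4(m+2\epsilon)$.

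We now remove the truncation. For each $n$, choose $\Lambda$ with $\Lambda(U)=U$ for $|U|\le n$. Then choose a logarithmic cutoff $b$, equal to $1$ for $\rho\ge1/n$, with $4R\sup\Lambda^2\int\rho\,b'^2d\rho\le1/n$. Let $\Psi_n$ be the resulting map, and put $\mathcal B_n=\{\rho<1/n\}\cup\{|U_n|>n\}$. On $\Omega$ we have
\[
\mathcal G\ge e(\Psi_n)-\tfrac14|\nabla(U_n-\lambda)|^2\ge\big(1-\tfrac12\mathbf 1_{\mathcal B_n}\big)e(\Psi_n)-|\Lambda b'|^2,
\]
and outside $S_R$ we have $\mathcal G=e(\Psi_n)$. Therefore
\begin{equation}\label{almost}
\int_{\C_+}\rho\,\big(1-\tfrac12\mathbf 1_{\mathcal B_n}\big)e(\Psi_n)\le4(m+2\epsilon)+\frac1n .
\end{equation}

Closed sets of zero capacity are removable for $W^{1,1}$. On bounded sets, $e^{U_n}/\rho=1/|\eta|$ has a positive lower bound independent of $n$. On $\{|w|>2R\}$, the map $\Psi_n$ consists of the fixed data of the end, written in a coordinate from a compact family. By \eqref{almost} and the Poincar\'e inequality, $U_n,\chi_n,\psi_n$ are bounded in $H^1_{loc}(\C_+)$, $\omega_n$ is bounded in $L^2_{loc}$, and $v_n$ is bounded in $W^{1,3/2}_{loc}$. Pass to a weak and almost everywhere limit $\Psi$. Then $\omega_n\rightharpoonup\omega$ and $\mathbf 1_{\mathcal B_n}\to0$ almost everywhere. Lower semicontinuity gives $I(\Psi)\le m+2\epsilon$.

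On $\{|w|>2R\}$ the limit again consists of the data of the end. Integrating the bounds $|d\chi|+|d\psi|=\rho\,o(r^{-3/2})$ and $|\omega|=\rho^2o(r^{-3/2})$ from the axis shows that $\Psi$ is admissible.
\end{proof}

\section{Harmonic maps with several punctures}\label{sec5}

In this section $\Delta$ is the Laplacian of $\R^3$ and $\Delta_2=\partial_\rho^2+\partial_z^2$. We assume $p_+\ne p_-$, and we write $e(\Psi)=e_1+e_2+e_3$ for the three terms of the energy density, in the order in which they were defined. We also put $\nabla\Psi=\nabla\Phi+\nabla\log\rho\otimes\partial_u$, so that $e(\Psi)=|\Psi_\rho|^2+|\Psi_z|^2$.

\subsection{Minimizers}
Consider punctures $z_1<\dots<z_N$ on the axis, and constants $p_-=p_0,p_1,\dots,p_N=p_+$ on the complementary intervals, which we call rods. Put $r_i=|w-z_i|$. A \emph{competitor} for these data is a map $\Psi\in W^{1,1}_{loc}$ of finite energy such that:
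\begin{itemize}
\item $\Psi$ satisfies \eqref{decay} and takes the value $p_j$ on the $j$th rod;
\item near $z_i$, the map $\Phi$ is within bounded distance of $(\log(r_i/\rho),p_{i-1})$ for $z\le z_i$, and of $(\log(r_i/\rho),p_i)$ for $z\ge z_i$.
\end{itemize}

We use the following existence theorem \cite[Section 3]{KW}; see also \cite[Section 2.3]{HKWX3}. Discard the punctures with $p_{i-1}=p_i$. Then there is an axially symmetric harmonic map $\Phi_*$ on $\R^3$ minus the axis whose distance from a model map is bounded and tends to zero at infinity. The model map is an extreme Kerr--Newman map, with the appropriate constants, near each puncture and near infinity. Near compact parts of the $j$th rod it is within bounded distance of $(-\log\rho,p_j)$. For a single puncture, $\Phi_*$ is the extreme Kerr--Newman map, and $I(\Psi_*)=\mKN$ \cite{Costa,KW}.

The distance between two harmonic maps is subharmonic, so the distance to the model map is $O(1/r)$ at infinity. The harmonic map equations give $\Delta U=2e_2+e_3$, and hence
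\begin{equation}\label{sub}
\Delta e^{2U}\ge2e^{2U}e(\Psi).
\end{equation}
The next lemma is a quantitative form of part of Nguyen's regularity theory \cite{Ng}. We include a proof because we need uniform constants.

\begin{lemma}\label{axis}
Let $\Phi$ be axially symmetric and harmonic on $B_2$ minus the axis, within distance $D$ of $(-\log\rho,0)$. Then on $B_{1/2}$ we have $U\in C^1$ and $e(\Psi)\le C(D)\rho^{-1/2}$. Moreover $\Psi$ takes the value $0$ on the axis, and $|\Psi_z|^2-U_z^2\to0$ as $\rho\to0$.
\end{lemma}

\begin{proof}
The axis is removable for bounded subharmonic functions. So \eqref{sub} gives $\int_{B_s}e(\Psi)\le Cs$ on interior balls of radius $s$, and Bochner's formula then gives $|\nabla\Phi|\le C/\rho$. The distance between $\Phi$ and its translate by $s$ in $z$ is bounded and subharmonic, with $L^2$ norm at most $Cs$. Hence $|\Phi_z|\le C$. Interior estimates for the Jacobi field $\Phi_z$ give $|\nabla\Phi_z|\le C/\rho$. By the harmonic map equation, $P=\rho\Phi_\rho$ therefore satisfies
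\[
|\nabla_\rho P|=\rho|\nabla_z\Phi_z|\le C .
\]

Decompose $P=a\,\partial_u+P^\perp$ orthogonally, so that $a=\rho U_\rho-1$. On the target, $\nabla^2u(P,P)\ge|P^\perp|^2$. So $a+C\rho$ is nondecreasing in $\rho$. Since $U$ is bounded, it follows that $a\to-1$ and $a+1\le C/|\log\rho|$. In particular $a\le-\frac34$ for $\rho\le\rho_1(D)$. For such $\rho$,
\[
\rho\,\partial_\rho|P^\perp|^2=2\rho\langle\nabla_\rho P,P^\perp\rangle-2a\nabla^2u(P,P)\ge\tfrac32|P^\perp|^2-C\rho|P^\perp| .
\]
Integrating from $\rho$ to $\rho_1$ gives $|P^\perp|\le C\rho^{3/4}$. Thus $|\chi|+|\psi|\le C\rho^{7/4}$, $|v|\le C\rho^{11/4}$, and $0\le\Delta U\le C\rho^{-1/2}$. So $U$ is bounded in $W^{2,7/2}\subset C^1$. This proves all but the last assertion.

For the last assertion, rescale by $1/\rho$ at points tending to the axis, and compose with dilations of the target. The maps converge to $(-\log\rho,0)$, and the fields $\Phi_z$ subconverge to a bounded Jacobi field along this map. Each component $y$ of the limit which is normal to $\partial_u$ satisfies $\Delta y=y/\rho^2$ or $\Delta y=4y/\rho^2$. Comparison with small multiples of the supersolution $\rho^{-1/4}+r^{1/4}$ shows that $y=0$.
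\end{proof}

After an isometry of the target, the lemma applies to $\Phi_*$ along the rods, and uniformly at all scales near the punctures and near infinity. By \eqref{sub} and scaling, the energy in $B_s(z_i)$ is $O(s)$. The energy near infinity is finite by \eqref{sub}, because $U=O(1/r)$. Thus $\Psi_*$ is a competitor. The following convexity argument is that of \cite{SZ,KW}, adapted to our class of maps.

\begin{lemma}\label{min}
Every competitor $\Psi$ satisfies $I(\Psi)\ge I(\Psi_*)$.
\end{lemma}

\begin{proof}
Let $\dot\Phi=\exp_{\Phi_*}^{-1}\Phi$ and $\kappa=u-u_*-du(\dot\Phi)$. Then $|\kappa|\le|\dot\Phi|^2$. Energy density is convex along geodesic homotopies, so $|\nabla\Phi|^2\ge|\nabla\Phi_*|^2+2\dv\langle\nabla\Phi_*,\dot\Phi\rangle$ in $\R^3$ minus the axis. Since $\log\rho$ is harmonic, this is equivalent to
\[
e(\Psi)-e(\Psi_*)\ge2\dv\big(\langle\nabla\Psi_*,\dot\Phi\rangle+\kappa\nabla\log\rho\big).
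\]
Integrate against $\xi_1(\rho)\xi_2$, where $\xi_1$ is a logarithmic cutoff at the axis, and $\xi_2$ is a radial cutoff on dyadic annuli about the punctures and infinity.

Near compact parts of the rods, $\dot\Phi$ is bounded. There $\kappa\to0$, because both maps approach a geodesic along which $u$ is affine. So the terms containing $\xi_1'$ tend to zero as $\xi_1\to1$. An annulus of radius $s$ contributes at most $C(\delta+\delta^{1/2})$, where $\delta=s^{-2}\int|\dot\Phi|^2$ over the annulus. This tends to zero, since $|\dot\Phi|=O(|\log r_i|)$ at all punctures, discarded or not, and $|\dot\Phi|=o(r^{-1/2})$ at infinity.
\end{proof}

\subsection{Moving the punctures together}
Let $\Psi=\Psi_*$. Its Weyl conformal factor, which in this subsection we call $\alpha$, is defined up to a constant by
\[
\alpha_\rho=\rho\big(|\Psi_\rho|^2-|\Psi_z|^2\big),\qquad \alpha_z=2\rho\langle\Psi_\rho,\Psi_z\rangle .
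\]
The harmonic map equations make this system integrable and give
\begin{equation}\label{lap}
\Delta_2\alpha=-e_1+3e_2+e_3 .
\end{equation}
Now $(\alpha_\rho+i\alpha_z)/\rho$ is the sum of the squares of the four components of $\Psi_\rho+i\Psi_z$. So $|\nabla\alpha|/\rho\ge e_1-e_2-e_3$, and
\begin{equation}\label{hkwx}
\Delta_2\alpha+\rho^{-1}|\nabla\alpha|\ge0 .
\end{equation}
Formulas \eqref{lap} and \eqref{hkwx} are \cite[Lemma 3.1 and Proposition 3.2]{HKWX3}. The idea of examining a maximum point of $U$ on a rod also comes from \cite{HKWX2,HKWX3}.

\begin{prop}\label{virial}
The harmonic map $\Psi_*$ satisfies $\int_{\C_+}\rho\,(e_1-3e_2-e_3)\ge0$.
\end{prop}

\begin{proof}
We have $|\nabla\alpha|\le\rho\,e(\Psi)$. By Lemma \ref{axis}, $\alpha$ extends continuously to the $j$th rod with a constant value $\alpha_j$. Also $|\nabla\alpha|\le C/r_i$ near $z_i$ and $|\nabla\alpha|\le C/r$ near infinity. Integrating along half circles shows that $\alpha$ is bounded. Since the energy is finite, there are radii $r_n\to\infty$ with
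\begin{equation}\label{radii}
r_n\int_{|w|=r_n}|\nabla\alpha|\,ds\to0 .
\end{equation}
Hence $\alpha_0=\alpha_N$, and we normalize this value to be zero.

We claim that $\bar\alpha:=\sup\alpha$ equals one of the $\alpha_j$. By \eqref{hkwx} and the strong maximum principle, this is clear unless the supremum is approached at a puncture or at infinity. In that case, rescale so that a maximizing sequence lies on the unit half circle. The rescaled functions subconverge locally uniformly up to the two half axes, and smoothly in $\C_+$. The limit satisfies \eqref{hkwx} and attains $\bar\alpha$. So it attains $\bar\alpha$ on a half axis, where it equals some $\alpha_j$. This proves the claim.

Suppose $\bar\alpha>0$. Then $\bar\alpha=\alpha_j$ for a bounded rod, and $\bar\alpha-\alpha>0$ in $\C_+$. Since $U\to-\infty$ at both ends of this rod, the rod contains a point where $U_z=0$. Translate this point to $z=0$. By Lemma \ref{axis}, $\Psi_z(\rho,0)\to0$. Since $\alpha_\rho\ge-\rho|\Psi_z|^2$, we get
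\begin{equation}\label{flat}
\bar\alpha-\alpha(\rho,0)=o(\rho^2).
\end{equation}

On the other hand, let $y=\rho^2+\rho^3-z^6$. On the set $\{y>0,\ 0<\rho<\delta\}$ we have $z^6\le2\rho^2$, and therefore
\[
\rho^{-1}|\nabla y|\le\frac{y_\rho}{\rho}+\frac{y_z^2}{2\rho y_\rho}\le2+3\rho+18z^4<2+6\rho-30z^4=\Delta_2y
\]
if $\delta$ is small. By \eqref{hkwx}, for $c>0$ the function $\bar\alpha-\alpha-cy$ has no interior minimum on this set. For small $c$ it is nonnegative on the boundary. Hence $\bar\alpha-\alpha(\rho,0)\ge c\rho^2$, which contradicts \eqref{flat}.

Thus $\alpha_j\le0$ for every $j$. Finally, integrate $\rho\Delta_2\alpha=\dv(\rho\nabla\alpha-\alpha\nabla\rho)$ over $\C_+$. The punctures contribute nothing, and by \eqref{radii} neither does infinity. So
\[
\int_{\C_+}\rho\,\Delta_2\alpha=\int_\R\alpha(0,z)\,dz\le0,
\]
and the proposition follows from \eqref{lap}.
\end{proof}

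\begin{cor}\label{mono}
Let $\Psi_s$ be the harmonic map with punctures $sz_1,\dots,sz_N$ and the same constants $p_j$. Then $I(\Psi_s)\le I(\Psi_1)$ for $0<s\le1$.
\end{cor}

\begin{proof}
The map $\Psi_s(\cdot/t)$ is a competitor for the punctures $tsz_i$. The three terms of its energy are those of $\Psi_s$ multiplied by $t$, $t^{-3}$, and $t^{-1}$. By Lemma \ref{min} and Proposition \ref{virial},
\[
I(\Psi_{ts})\le\big(1+C(1-t)^2\big)I(\Psi_s)\qquad\text{for }\tfrac12\le t\le1,
\]
with an absolute constant $C$. Starting from $\Psi_1$, apply this $n$ times with $t=s^{1/n}$, and let $n\to\infty$.
\end{proof}

\section{Proof of main results}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume $p_+\ne p_-$, since otherwise $\mKN=0$.

We shall use the following cone construction twice. Let $D$ be a half disc of radius $\delta$, or a rectangle with sides comparable to $\delta$, whose base lies on the axis and has midpoint $x_0$. Let $\partial'D$ be the part of its boundary in $\C_+$. Given $\Psi$ on $\partial'D$ and $0<t\le1$, define the extension at the point $x_0+s(x-x_0)$, where $x\in\partial'D$ and $0<s\le1$, by
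\[
p=p(x),\qquad U=U(x)+\min\big(0,\log(s/t)\big).
\]
At this point $e^U/\rho$ is at most $1/t$ times its value at $x$. Derivatives are multiplied by at most $C/s$, while $\rho$ is multiplied by $s$. Hence the extension satisfies
\begin{equation}\label{cone}
\int_D\rho\,e\le C\delta t^{-4}\int_{\partial'D}\rho\,e^{\top}+C\delta t,
\end{equation}
where $e^\top$ is the part of the energy density containing tangential derivatives. The last term comes from $\log(s/t)$.

Let $\Psi$ be admissible. Choose $L$ larger than the radius of the half disc in the definition. For small $\delta$, let $\epsilon_\delta$ be the integral of $\rho\,e(\Psi)$ over $\{\rho<2\delta,\ |z|<L\}$, so that $\epsilon_\delta\to0$. Choose $\rho_1\in(\delta,2\delta)$ such that $\Psi$ is absolutely continuous on $\{\rho=\rho_1\}$ and
\[
\delta\int_{-L}^L\rho_1\,e(\Psi)(\rho_1,z)\,dz\le\epsilon_\delta .
\]
Divide $\{\rho<\rho_1,\ |z|<L\}$ into rectangles of width between $\delta$ and $2\delta$. Keep the values of $\Psi$ on their tops and on the two sides $z=\pm L$. On every other side, use the constant value which $\Psi$ has at its top vertex. Fill in each rectangle by the cone construction. The result $\Psi'$ is a competitor for finitely many punctures, and \eqref{cone} gives
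\[
I(\Psi')\le I(\Psi)+Ct^{-4}(\epsilon_\delta+\delta^3)+CLt .
\]
The error is arbitrarily small if we choose first $t$ and then $\delta$ small. By Lemma \ref{min}, it is therefore enough to prove that $I(\Psi_1)\ge\mKN$ for each harmonic map $\Psi_1$ of Section \ref{sec5}, with punctures in $(-L,L)$.

By Corollary \ref{mono}, $I(\Psi_s)\le I(\Psi_1)$. So for small $s$ there is a radius $\delta\in(sL,\sqrt sL)$ with
\[
\delta\int_{|w|=\delta}\rho\,e(\Psi_s)\le C/|\log s| .
\]
Replace $\Psi_s$ in the half disc of radius $\delta$ by its cone with $t=1$. This gives a competitor with a single puncture and constants $p_\pm$. By Lemma \ref{min} and \eqref{cone},
\[
\mKN\le I(\Psi_1)+C/|\log s|+C\sqrt s .
\]
Letting $s\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Given $\epsilon>0$, Propositions \ref{smooth} and \ref{mass} provide an admissible map with the constants \eqref{constants} and with $I(\Psi)\le m+2\epsilon$. Theorem \ref{thm2} gives $\mKN\le m+2\epsilon$. Now let $\epsilon\to0$.
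\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Define the potentials from the original data, and then replace $k$ by zero. Since the original data are maximal and $\mu\ge0$,
\[
\tfrac12R(g_0)\ge\tfrac12R(g)\ge\tfrac12|k|^2+|E|^2+|B|^2\ge\sum_i|a_i|^2\ge\mathcal E(V).
\]
So $(g,0)$ satisfies \eqref{dec} with these potentials. It also satisfies \eqref{jump}, and its boundary is weakly trapped. Apart from the assumptions on the ends, this is all that Propositions \ref{smooth} and \ref{mass} use, and we conclude as before.
\end{proof}

\end{document}
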